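# A pro-$p$ Tarski monster and the converse to the Barnea–Shalev theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ we construct a $2$-generator pro-$p$ group that is not $p$-adic analytic and in which every non-trivial closed subgroup is open or isomorphic to $\mathbb Z_p$. Its Hausdorff spectrum is $\{0,1\}$ with respect to every filtration series. Hence a finite Hausdorff spectrum does not characterise $p$-adic analytic groups, and a Noetherian pro-$p$ group need not have finite rank. For soluble groups, where the characterisation does hold, we strengthen the theorem of Klopsch, Thillaisundaram and Zugadi-Reizabal and extend it to the lower $p$-series.

## 1. Introduction

Throughout, $p$ is any prime. Subgroups are closed, homomorphisms are continuous, and generation is topological. The *rank* of a pro-$p$ group is the supremum of the generator numbers $d(H)$ of its subgroups. A pro-$p$ group is $p$-adic analytic if and only if it has finite rank [DDMS].

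A *filtration series* $\mathcal S$ of an infinite pro-$p$ group $G$ is a descending chain of open normal subgroups $G_i$ with trivial intersection. By [BS], the Hausdorff dimension of $H\le G$ is
$$\operatorname{hdim}^{\mathcal S}_G(H)=\liminf_{i\to\infty}\frac{\log|HG_i:G_i|}{\log|G:G_i|}.$$
The set of these numbers is the *Hausdorff spectrum* $\operatorname{hspec}^{\mathcal S}(G)$. The standard series are the $p$-power series $\mathcal P$, the iterated $p$-power series $\mathcal P^*$, the Frattini series $\mathcal F$, the dimension subgroup series $\mathcal D$ and the lower $p$-series $\mathcal L$.

### Previous results

Barnea and Shalev [BS] proved that $p$-adic analytic pro-$p$ groups have finite spectrum for $\mathcal P$. This was extended to $\mathcal F$ and $\mathcal D$ by Klopsch, Thillaisundaram and Zugadi-Reizabal [KTZ], and to $\mathcal L$ by de las Heras, Klopsch and Thillaisundaram [HKT1]. The converse is a long-standing problem, going back to [BS]; see [KTZ, Problems 1.4(3)].

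> If a finitely generated pro-$p$ group has finite Hausdorff spectrum with respect to a standard series, must it be $p$-adic analytic?

The main theorem of [KTZ], Theorem 1.7, gives a positive answer for soluble groups and $\mathcal S\in\{\mathcal P,\mathcal F,\mathcal D\}$. It shows that the spectrum of a non-analytic finitely generated soluble group contains an interval. The case of $\mathcal L$ is left open there.

Later work excluded further potential counterexamples. For instance, non-abelian finite direct products of finitely generated free pro-$p$ groups have spectrum $[0,1]$ for $\mathcal F$ and $\mathcal D$ [GGK] and for $\mathcal L$ [HKT2]. The general problem is recorded in [HKT2] as open for each of the five series.

### New results

We answer the question in the negative, for all series at once.

**Theorem A.** *For every prime $p$ there is a $2$-generator torsion-free pro-$p$ group $G$ that is not $p$-adic analytic and has the following properties.*

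1. *Every non-trivial closed subgroup of $G$ is open or isomorphic to $\mathbb Z_p$.*
2. *$\operatorname{hspec}^{\mathcal S}(G)=\{0,1\}$ for every filtration series $\mathcal S$ of $G$.*

In particular, every closed subgroup of $G$ is finitely generated. So Theorem A also answers negatively the question, usually attributed to Lubotzky and Mann, whether Noetherian pro-$p$ groups have finite rank.

Thus solubility cannot be dropped from the theorem of [KTZ]. Under that hypothesis, we strengthen its conclusion and settle the case left open there.

**Theorem B.** *Let $G$ be a finitely generated soluble pro-$p$ group that is not $p$-adic analytic.*

1. *$\operatorname{hspec}^{\mathcal S}(G)=[0,1]$ for $\mathcal S\in\{\mathcal P,\mathcal F,\mathcal D\}$.*
2. *$\operatorname{hspec}^{\mathcal L}(G)$ contains an interval of positive length.*

### Method

Openness can be certified in a finite quotient: a subgroup that covers $M/\Phi(M)$ contains $M$. We build the group in Theorem A as an inverse limit of such certificates. At each stage we keep an auxiliary group of infinite rank, essentially an open subgroup of a wreath product, in which all earlier certificates remain valid. Sections 3–5 show how to modify it so that a further family of subgroups becomes open. Section 6 takes the limit. Section 7, which proves Theorem B, is independent of the construction.

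The use of functions whose supports meet in one point comes from the embedding technique of B. H. and H. Neumann [NN]. The subgroup in Lemma 4.1 is modelled on the groups of polynomial sequences of Lazard and Leibman. Forcing a "small or finite index" dichotomy in a limit is also the strategy, with different tools, behind the residually-$p$ monsters of Ershov and Jaikin-Zapirain [EJ].

## 2. Preliminaries

We write $X'=[X,X]$, and regard elementary abelian groups as $\mathbb F_p$-spaces. We often use the Frattini argument: for $M\trianglelefteq X$ and $H\le X$,
$$M\le H\Phi(M)\ \Longrightarrow\ M\le H. \tag{2.1}$$
The subgroups of a profinite group $X$ form a compact space $\operatorname{Sub}(X)=\varprojlim\operatorname{Sub}(X/N)$, where $N$ runs over the open normal subgroups.

**Lemma 2.1.** *Let $\mathcal H\subseteq\operatorname{Sub}(X)$ be closed, let $X_0\trianglelefteq X$ be open, and let $\psi$ be a homomorphism from $X_0$ to a finitely generated pro-$p$ group $B$. If $\psi(H\cap X_0)$ is open for every $H\in\mathcal H$, then these images contain a common open subgroup.*

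*Proof.* Given $H\in\mathcal H$, choose an open normal subgroup $B_0$ of $B$ inside $\psi(H\cap X_0)$. Choose an open normal subgroup $N$ of $X$ with $N\le X_0$ and $\psi(N)\le\Phi(B_0)$. If $H_1N=HN$, then $B_0\le\psi(H_1\cap X_0)$ by (2.1). Now use compactness. ∎

**Lemma 2.2.**

(a) *For each $c$ there is $\beta(c)$ such that every $p$-group of automorphisms of a finite abelian $p$-group $A$ with $d(A)\le c$ has rank at most $\beta(c)$.*

(b) *There is $r=r(p)\ge2$ such that every finite $p$-group of rank greater than $r$ has an elementary abelian subgroup of dimension $2p+2$.*

*Proof.* Write $A$ as a quotient of $\mathbb Z_p^{d}$ with $d=d(A)$. Every automorphism of $A$ lifts to $\mathrm{GL}_d(\mathbb Z_p)$, which has finite rank. This gives (a). A maximal abelian normal subgroup of a finite $p$-group is self-centralising, so $r=2p+1+\beta(2p+1)$ works in (b). ∎

**We fix this $r$ from now on.**

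For a finite $p$-group $K$, choose a presentation $K=F/R$ with $F$ free pro-$p$ and $4\le d(F)<\infty$. Put
$$K^+=F/\Phi(R),\qquad J_K=R/\Phi(R).$$
Thus $K^+$ is a finite extension of $K$ with kernel $J_K$, and $\dim J_K\ge4$.

**Lemma 2.3.** *If $H\le K^+$ has image $\bar H\neq1$ in $K$, then*
$$\dim(H\cap J_K)\ge1+|\bar H|\,(d(\bar H)-1).$$

*Proof.* Choose $x_1,\dots,x_d\in F$ that map into $H$ and onto a minimal generating set of $\bar H$. Put $F_0=\langle x_1,\dots,x_d\rangle$. The $x_i$ can be completed by elements of $R$ to a basis of the free pro-$p$ group $F_0R$.

The retraction $F_0R\to F_0$ killing the added basis elements commutes with the projection to $K$. It therefore retracts $R$ onto $R_0=F_0\cap R$. Hence $R_0/\Phi(R_0)$ embeds in $H\cap J_K$, and Schreier's formula gives its dimension. ∎

### Wreath products

For a finite set $\Omega$, write $B\wr\Omega=B^\Omega\rtimes\operatorname{Sym}(\Omega)$. A homomorphism $\theta\colon X\to B\wr\Omega$ amounts to a left action of $X$ on $\Omega$ together with *components* $\theta_\omega\colon X\to B$ satisfying
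$$\theta_\omega(xy)=\theta_{y\omega}(x)\,\theta_\omega(y).$$
Each $\theta_\omega$ is a homomorphism on the stabiliser $X_\omega$. For a finite group $S$, the regular wreath product $B^S\rtimes S$ is a subgroup of $B\wr S$.

Given also $\vartheta\colon B\to C\wr\Xi$, we obtain a composite $X\to C\wr(\Xi\times\Omega)$. Its action is $x(\xi,\omega)=(\theta_\omega(x)\xi,x\omega)$, and its components are $\vartheta_\xi\circ\theta_\omega$.

For $\Sigma\subseteq\Omega$, call $H\le X$ **$\Sigma$-open** if $(\theta_\omega)_{\omega\in\Sigma}$ maps $\bigcap_{\omega\in\Sigma}H_\omega$ onto an open subgroup of $B^\Sigma$. This property passes to open subgroups of $H$ and to subsets of $\Sigma$. If $\vartheta$ has open image, then a $\Sigma$-open subgroup is $(\Xi\times\Sigma)$-open for the composite.

## 3. Frames

Let $\zeta$ be a primitive $p$th root of unity, and put
$$\mathcal O=\mathbb Z_p[\zeta],\qquad D=\mathcal O\rtimes\langle\zeta\rangle,\qquad D_j=D/p^j\mathcal O\quad(j\ge1).$$
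The groups $D$ and $D_j$ have rank at most $p$ and abelianisation $\mathbb F_p^2$. Let $D$ act on $L=\mathbb F_p[[D]]$ by left multiplication, and put
$$T=L\rtimes D.$$
This is a $3$-generator pro-$p$ group of infinite rank with $T/T'\cong\mathbb F_p^3$. In particular $T'=\Phi(T)$. Let $\rho\colon T\to\langle\zeta\rangle$ be the projection, with kernel $T_0=L\rtimes\mathcal O$.

A **frame** for a pro-$p$ group $X$ is a homomorphism $\theta\colon X\to T\wr\Omega$ with finite kernel and open image, where $\Omega\ne\varnothing$. A framed group is finitely generated and has infinite rank.

### 3.1. Separating subgroups

Let $e_1,\dots,e_t$ be the standard basis of $\mathbb F_p^t$, where $t\ge2$, and let $\Delta$ be a finite set. Call a subgroup of $(\mathbb F_p^t)^\Delta$ **separating** if, for all $\delta\in\Delta$ and $i\ne k$, it contains two functions whose supports meet only in $\delta$ and whose values at $\delta$ are $e_i$ and $e_k$. A direct product of separating subgroups is separating on the disjoint union of the underlying sets.

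**Lemma 3.1.** *Let $C$ be a pro-$p$ group with $C/C'=\mathbb F_p^t$. If $H\le C^\Delta$ has separating image in $(C/C')^\Delta$, then $H'=(C')^\Delta$.*

*Proof.* The group $H$ projects onto each factor $C$. The commutators of lifts of the given pairs of functions generate $(C'/\gamma_3C)^\Delta$. By taking further commutators with $H$, one coordinate at a time, we see that $\gamma_nH$ covers $(\gamma_nC/\gamma_{n+1}C)^\Delta$ for every $n\ge2$. The claim follows because $H'$ is closed. ∎

**Lemma 3.2.** *Let $L_0$ be an open submodule of $L$, and let $t\ge2$. For some $j$ there is a homomorphism $\sigma\colon T\to(\mathbb F_p^t)^{D_j}\rtimes D_j$, lying over the natural map $T\to D_j$, such that $\sigma(L_0)$ is separating.*

*Proof.* Let $u\in D$ be the element $1\in\mathcal O$, written multiplicatively. Choose a power $q$ of $p$ with $1-u^q\in L_0$. Put $n_i=3q\cdot2^i$ for $1\le i\le t$, and take $p^j>2n_t$. For $f\in L$, let $\bar f$ be the coefficient function of its image in $\mathbb F_p[D_j]$. Define
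$$\sigma(f)(d)=\sum_a\bar f(du^{n_a})\,e_a .$$
This map is $D$-equivariant, so it extends to $T$.

For $i\neq k$, consider the elements $f=u^{n_i}(1-u^q)$ and $g=u^{n_k}(1-u^{-q})$ of $L_0$. The supports of $\sigma(f)$ and $\sigma(g)$ consist of powers $u^m$ with, respectively,
$$m\in\{n_i-n_a,\ n_i-n_a+q\}_{1\le a\le t},\qquad m\in\{n_k-n_b,\ n_k-n_b-q\}_{1\le b\le t}.$$
By the choice of $j$, distinct integers in these lists give distinct powers of $u$. Reducing modulo $3q$ shows that a common value requires $2^i+2^b=2^k+2^a$, hence $a=i$ and $b=k$. So the supports meet only in the identity, where the values are $e_i$ and $e_k$. Translate by $D$ to treat the other points. ∎

### 3.2. A criterion for openness

For a framed group $X$ and $H\le X$, put
$$X_0=\theta^{-1}(T_0^\Omega),\qquad H^*=(H\cap X_0)'.$$
Then $X_0$ is open and normal in $X$, and $\theta(H^*)\le L^\Omega$.

**Lemma 3.3.**

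(a) *If $H$ is $\Sigma$-open, then $H^*$ has open image in $L^\Sigma$.*

(b) *Suppose that $\Omega$ is partitioned into $H$-invariant blocks and that $H$ is $\Sigma$-open for every block $\Sigma$. Suppose also that, for any $\alpha_1,\alpha_2$ in different blocks, some $h\in H$ fixes both points and satisfies*
$$\rho\theta_{\alpha_1}(h)\ne1,\qquad\rho\theta_{\alpha_2}(h)=1.$$
*Then $H$ is open in $X$.*

*Proof.* If $L_0$ is an open submodule of $L$, then $L_0\rtimes p^c\mathcal O$ is open in $T$, hence finitely generated. Therefore $[L_0,p^c\mathcal O]$ is open in $L$. This proves (a), since the image of $H\cap X_0$ contains some $(L_0\rtimes p^c\mathcal O)^\Sigma$.

For (b), the finite group $H/(H\cap X_0)$ acts by conjugation on $(T_0/L)^\Omega=\mathcal O^\Omega$, and hence on $\mathbb Q_p(\zeta)^\Omega$. It permutes the summands, and $h\in H_\alpha$ acts on the $\alpha$-summand as multiplication by $\rho\theta_\alpha(h)$.

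Let $f\colon\mathbb Q_p(\zeta)^{\Sigma_1}\to\mathbb Q_p(\zeta)^{\Sigma_2}$ be an $H$-equivariant $\mathbb Q_p$-linear map, for distinct blocks $\Sigma_1,\Sigma_2$. Its entry $f_{\alpha_2\alpha_1}$ satisfies $f_{\alpha_2\alpha_1}\circ(\rho\theta_{\alpha_1}(h)-1)=0$, with $h$ as in the hypothesis. Hence $f=0$. By Maschke's theorem, different blocks have no irreducible constituent in common.

The image of $H\cap X_0$ spans a submodule that projects onto $\mathbb Q_p(\zeta)^\Sigma$ for each block $\Sigma$. This submodule is therefore everything. So the image of $H\cap X_0$ in $\mathcal O^\Omega$ contains $(p^c\mathcal O)^\Omega$ for some $c$.

Fix $\alpha\in\Omega$. By (a), $\theta_\alpha(H^*)$ contains an open submodule $L_0$. Take commutators of $H^*$ with those elements of $H\cap X_0$ whose image in $\mathcal O^\Omega$ is supported at $\alpha$. Since $L$ is abelian, these commutators have trivial components away from $\alpha$. At $\alpha$ they generate a subgroup containing $[L_0,p^c\mathcal O]$.

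Thus $\theta(H)$ contains an open subgroup of $L^\Omega$ and is open modulo $L^\Omega$. It is therefore open, and so is $H$, because $\ker\theta$ is finite. ∎

### 3.3. Detecting linear independence

In the next lemma, $K$ acts on $J$ by $g\cdot v=gvg^{-1}$.

**Lemma 3.4.** *Let $K$ be a finite $p$-group and $J$ an elementary abelian normal subgroup with $\dim J\ge4$. There exist*

- *an open pro-$p$ subgroup $B$ of some $T\wr\Xi$,*
- *an epimorphism $B\to K$, $b\mapsto\bar b$, whose kernel has finite abelianisation, and*
- *a map $k\colon\Xi\to K$ with $k(b\xi)=\bar b\,k(\xi)$,*

*with the following property. For $i=1,2$, let $\xi_i\in\Xi$, let $\tau_i\in T/T'$, and let $x_i,y_i\in B$ have images in $J$. Suppose that the four vectors*
$$k(\xi_i)^{-1}\cdot\bar x_i,\qquad k(\xi_i)^{-1}\cdot\bar y_i\qquad(i=1,2)$$
*are linearly independent. Then there is a group word $\mathsf w$ such that, for both $i$, the element $\mathsf w(x_i,y_i)$ acts trivially on $\Xi$ and its $\xi_i$-component is $\tau_i$ modulo $T'$.*

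*Proof.* Let $\mathfrak L_n$ be the degree-$n$ part of the free Lie algebra on two generators over $\mathbb F_p$, viewed inside the free associative algebra. For $\ell\in\mathfrak L_n$ and $v,w\in J$, we have $\ell(v,w)\in J^{\otimes n}$.

Choose a linear map $\chi\colon J^{\otimes n}\to T/T'$ uniformly at random. If $v_1,w_1,v_2,w_2$ are independent, the two evaluation maps embed $\mathfrak L_n\oplus\mathfrak L_n$ in $J^{\otimes n}$. Hence
$$\mathfrak L_n\to(T/T')^2,\qquad\ell\mapsto\bigl(\chi\ell(v_1,w_1),\ \chi\ell(v_2,w_2)\bigr) \tag{3.1}$$
is a uniformly random linear map. It fails to be onto with probability at most $p^{6-\dim\mathfrak L_n}$. There are at most $|J|^4$ quadruples, and $\dim\mathfrak L_n\to\infty$. So we can fix $n\ge2$ and $\chi$ such that (3.1) is onto for every independent quadruple.

Let $\mathfrak a$ be the augmentation ideal of the tensor algebra of $J$, truncated above degree $n$. Let $F\to K$ be an epimorphism from a finitely generated free pro-$p$ group, and let $F_J$ be the preimage of $J$. As $F_J$ is free, the map $F_J\to J=(1+\mathfrak a)/(1+\mathfrak a^2)$ lifts to $\mu\colon F_J\to1+\mathfrak a$.

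The open subgroup $U=\mu^{-1}(1+J^{\otimes n})$ maps trivially to $K$. It is also free, so the homomorphism $x\mapsto\chi(\mu(x)-1)$ lifts to $\phi\colon U\to T$.

Write $\ell\in\mathfrak L_n$ as a sum of Lie monomials, and let $\mathsf w_\ell$ be the corresponding product of group commutators. For $a,b\in F_J$ we have $\mu(\mathsf w_\ell(a,b))=1+\ell(\bar a,\bar b)$. Hence
$$\mathsf w_\ell(a,b)\in U,\qquad\phi(\mathsf w_\ell(a,b))\,T'=\chi\ell(\bar a,\bar b). \tag{3.2}$$
As $\dim J\ge4$, it follows that $\phi$ is onto.

Put $\Xi=F/U$, choose coset representatives $f_\xi$, and let $k(\xi)$ be the image of $f_\xi$ in $K$. Define $\vartheta\colon F\to T\wr\Xi$ by $\vartheta_\xi(x)=\phi(f_{x\xi}^{-1}xf_\xi)$, and set
$$B=(T')^\Xi\,\vartheta(F).$$
The map $F\to K$ factors through the action on $\Xi$, so it induces an epimorphism $B\to K$. Its kernel $B_1$ contains $(T')^\Xi$ and every $\vartheta(f_\xi Uf_\xi^{-1})$. The latter group fixes $\xi$, and its $\xi$-components fill $T$. So $B_1'$ contains $[T',T]^\Xi$, which is open because $T/T'$ is finite.

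Finally, modulo $(T')^\Xi$ the elements $x_i,y_i$ come from the normal subgroup $F_J$ of $F$. By (3.2), $\mathsf w_\ell(x_i,y_i)$ fixes every $\xi$, and its $\xi$-component modulo $T'$ is
$$\chi\ell\bigl(k(\xi)^{-1}\cdot\bar x_i,\ k(\xi)^{-1}\cdot\bar y_i\bigr).$$
Surjectivity of (3.1) completes the proof. ∎

## 4. Models and how to change them

In Sections 4 and 5, fix a finite $p$-group $Q$ and an elementary abelian normal subgroup $V$.

A **model** of $(Q,V)$ is a pro-$p$ group $X$ with an epimorphism $X\to Q$ whose kernel is $\Phi(M_X)$, where $M_X$ denotes the preimage of $V$. Models are finitely generated. For epimorphisms $Y\to X\to Q$ of pro-$p$ groups, the following facts are immediate.

- **(M1)** If $Y$ is a model, so is $X$.
- **(M2)** If $X$ is a model and $\ker(Y\to X)\le\Phi(M_Y)$, then $Y$ is a model.

A subgroup of a model is **big** if its image in $Q$ has rank greater than $r$. The big subgroups form a closed subset of $\operatorname{Sub}(X)$.

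A finite quotient of a framed model is **admissible** if both the map to $Q$ and the action on $\Omega$ factor through it. All maps between models below commute with the maps to $Q$.

### 4.1. Replacing the components

**Lemma 4.1.** *Let $B$ be a finitely generated pro-$p$ group. Let $B\to K$ be an epimorphism onto a finite group, whose kernel $B_1$ has finite abelianisation. For $S=D_m$ with $m$ large, there are an open subgroup $\hat B\le B^S\rtimes S$ and an epimorphism $\hat B\to K$, with kernel $C$, such that:*

(a) *each component of an element of $\hat B$ has the same image in $K$ as the element itself;*

(b) *$C'\ge(B_1')^S$;*

(c) *$\hat B/C'\cong K\times\mathbb F_p^t$ for some $t\ge2$, compatibly with the maps to $K$.*

*Proof.* Put $A=B_1/B_1'$, and regard $A^S=A\otimes\mathbb Z_p[S]$ as a $\mathbb Z_p[K\times S]$-module. In this ring, let $\mathfrak m$ be the ideal generated by $p$ and all $g-1$ with $g\in K$. Let $I$ be the ideal generated by all $s-1$ with $s\in S$, and put $\mathfrak n=\mathfrak m+I$.

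There is $a\ge1$, independent of $S$, with $\mathfrak m^aA^S=0$. Put $W=\mathfrak n^aA^S$. The ideals $\mathfrak m$ and $I$ commute, so expanding $\mathfrak n^{a+1}$ gives
$$\mathfrak nW=IW. \tag{4.1}$$

Take $|S|=p^l$ with $l>2a$. Choose $s_1,\dots,s_l$ such that each element of $S$ is uniquely $s_1^{i_1}\cdots s_l^{i_l}$ with all exponents in $\{0,\dots,p-1\}$. Then
$$\sum_{s\in S}s=\prod_{i=1}^l(1+s_i+\dots+s_i^{p-1})\in\mathfrak n^l.$$
So the constant functions in $A^S$ lie in $\mathfrak nW=IW$.

Let $\tilde W$ be the preimage of $W$ in $B_1^S$, and put
$$C=\tilde W\rtimes S,\qquad\hat B=C\cdot\operatorname{diag}(B).$$
The diagonal copy of $B$ normalises $C$, and $\operatorname{diag}(B_1)\le C$. This gives the epimorphism $\hat B\to K$ with kernel $C$, and (a).

Consider $\lambda=(1-s_1)\cdots(1-s_a)$ and $\nu=(1-s_{a+1})\cdots(1-s_{2a})$ in $I^a$. Their supports meet only in the identity, where both coefficients are $1$. For $b,c\in B_1$, the elements $(b^{\lambda_s})_s$ and $(c^{\nu_s})_s$ lie in $\tilde W$. Their commutator is $[b,c]$ in the identity coordinate and trivial elsewhere. Conjugating by $S$ gives (b).

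Consequently $C/C'=W/IW\times S/S'$. By (4.1), this group is elementary abelian and centralised by $\operatorname{diag}(B)$. Its dimension is at least $2$. Since $\operatorname{diag}(B_1)\le C'$, we obtain (c). ∎

**Proposition 4.2.** *Let $X$ be a model with a frame on $\Omega$, let $\kappa\colon X\to K$ be an admissible quotient, and let $B\to K$ be as in Lemma 4.1. Then there are a model $Y$ that is open in some $B\wr\Delta$, an epimorphism $\kappa_Y\colon Y\to K$, and an equivariant surjection $\Delta\to\Omega$, with the following properties.*

(a) *Every component of $y\in Y$ has image $\kappa_Y(y)$ in $K$.*

(b) *Let $H\le Y$ be such that $\kappa_Y(H)$ is elementary abelian and acts trivially on $\Omega$. Then $\kappa_Y(H_\delta)$ has codimension at most $2p$ in $\kappa_Y(H)$, for every $\delta\in\Delta$.*

(c) *Let $\Sigma\subseteq\Omega$ have preimage $\Delta_\Sigma$ in $\Delta$. If all big subgroups of $X$ are $\Sigma$-open, then all big subgroups of $Y$ are $\Delta_\Sigma$-open.*

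*Proof.* Take $S,\hat B,C,t$ from Lemma 4.1. By Lemma 2.1 there is an open submodule $L_0\le L$ such that:

- the image of $\ker\kappa$ in $T^\Omega$ contains $L_0^\Omega$;
- for every $\Sigma$ satisfying the hypothesis of (c) and every big $H\le X$, the image of $H\cap\ker\kappa$ in $T^\Sigma$ contains $L_0^\Sigma$.

Take $j$ and $\sigma$ from Lemma 3.2, and put $\tilde\Omega=D_j\times\Omega$. Composing the frame with $\sigma$ gives $X\to\mathbb F_p^t\wr\tilde\Omega$. Adjoin $\kappa$ to every component to get
$$X\longrightarrow(K\times\mathbb F_p^t)\wr\tilde\Omega=(\hat B/C')\wr\tilde\Omega.$$
The image $P$ is a finite $p$-group mapping onto $K$. It is a model by (M1).

Let $Y$ be the full preimage of $P$ in $\hat B\wr\tilde\Omega$, and put $\Delta=S\times\tilde\Omega$. Then $Y$ is an open pro-$p$ subgroup of $B\wr\Delta$, the kernel of $Y\to P$ is $(C')^{\tilde\Omega}$, and (a) holds.

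The subgroup $Y\cap C^{\tilde\Omega}$ lies in $M_Y$. Its image modulo $(C')^{\tilde\Omega}$ contains the separating subgroup $\sigma(L_0)^\Omega$. By Lemma 3.1, its derived subgroup is $(C')^{\tilde\Omega}$. So $Y$ is a model by (M2).

For (b), write $\delta=(s,d,\omega)$. The group $H$ acts on $D_j\times\{\omega\}$ through a homomorphism to $D_j$. The kernel acts on $S\times\{(d,\omega)\}$ through a homomorphism to $S$, whose kernel is $H_\delta$. Both $D_j$ and $S$ have rank at most $p$, which proves (b).

For (c), let $H\le Y$ be big, and put $\tilde\Sigma=D_j\times\Sigma$. Some big subgroup of $X$ has the same image in $P$ as $H$. Consider the elements of $H\cap\ker\kappa_Y$ that fix $\tilde\Sigma$ pointwise. Their components form a subgroup of $C^{\tilde\Sigma}$. By the choice of $L_0$, its reduction modulo $(C')^{\tilde\Sigma}$ contains $\sigma(L_0)^\Sigma$. By Lemmas 3.1 and 4.1(b), this subgroup contains $(B_1')^{\Delta_\Sigma}$, which is open in $B^{\Delta_\Sigma}$. ∎

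Whenever $B$ is open in some $T\wr\Xi$, the model $Y$ is framed by its inclusion in $T\wr(\Xi\times\Delta)$.

### 4.2. Making subgroups of small rank lift

If $Y\to X$ is an epimorphism of models with finite kernel, then a frame of $X$ gives a frame of $Y$ on the same set. If all big subgroups of $X$ are $\Sigma$-open, or all are open, then the same holds in $Y$.

**Proposition 4.3.** *Let $X$ be a model with a frame $\theta$ on $\Omega$, and let $P$ be a quotient of the permutation group induced by $X$ on $\Omega$. Let $E\to P$ be an extension whose kernel $A$ is elementary abelian and, as an $X$-module, a quotient of $\mathbb F_p[\Omega]^n$ for some $n$.*

*Then there is an epimorphism of models $Y\to X$ with finite kernel such that, for every $H\le Y$ of rank at most $r$, the map $H\to P$ lifts to a homomorphism $H\to E$.*

*Proof.* Let $C$ be the largest group of class $2$ generated by $t$ elements of order $p$. Then $C/C'=\mathbb F_p^t$, and $Z=C'$ is central and elementary abelian of dimension $\binom t2$.

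For $c_1,\dots,c_r\in C$, the subgroup of $Z$ generated by all $c_i^p$ and $[c_i,c_k]$ has order at most $p^{r^2}$. It depends only on the cosets $c_iZ$. The union of these subgroups therefore has at most $p^{rt+r^2}$ elements. For large $t$ we can choose, one basis vector at a time, an $n$-dimensional subspace $Z_0\le Z$ that meets this union trivially.

Then $Z_0$ meets the Frattini subgroup of $\langle c_1,\dots,c_r\rangle Z_0$ trivially, so it is a direct factor of that group. Thus
$$C\to C/Z_0\ \text{ splits over every subgroup generated by at most } r\text{ elements.} \tag{4.2}$$

Choose an open normal subgroup $N$ of $X$ that lies in $M_X$, acts trivially on $\Omega$, and meets $\ker\theta$ trivially. Choose an open submodule $L_0$ with $L_0^\Omega\le\theta(N)$. Lemma 3.2 gives a homomorphism $X\to\mathbb F_p^t\wr\tilde\Omega$, where $\tilde\Omega=D_j\times\Omega$.

Let $\hat X$ be the fibre product of $X$ and $C\wr\tilde\Omega$ over $\mathbb F_p^t\wr\tilde\Omega$. The kernel of $\hat X\to X$ is $Z^{\tilde\Omega}$. Let $\hat N$ be the preimage of $N$. The group $N\cap\theta^{-1}(L_0^\Omega)$ is abelian and has separating image. Applying Lemma 3.1 to the second projection of its preimage gives
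$$Z^{\tilde\Omega}\le[\hat N,\hat N]. \tag{4.3}$$

The normal subgroup $A_0=Z_0^{\tilde\Omega}\cong\mathbb F_p[\tilde\Omega]^n$ admits a module epimorphism $\varphi\colon A_0\to A$. Define
$$Y=(\hat X\times_PE)\big/\{(a,\varphi(a)):a\in A_0\}.$$
Since $\varphi$ is onto, the kernel of $Y\to X$ is the image of $Z^{\tilde\Omega}\times1$. Also, $\hat N\times1$ lies in the fibre product and maps into $M_Y$. So $Y$ is a model by (4.3) and (M2).

Let $H\le Y$ have rank at most $r$, and let $H_1$ be its image in $\hat X/A_0$. By Shapiro's lemma,
$$H^2(H_1,A_0)=\prod_\alpha H^2\bigl((H_1)_\alpha,Z_0\bigr),$$
where $\alpha$ runs over representatives of the $H_1$-orbits on $\tilde\Omega$. Restrict the extension $\hat X\to\hat X/A_0$ to $H_1$. The $\alpha$-entry of its class is the pullback of $C\to C/Z_0$ along the component map $(H_1)_\alpha\to C/Z_0$. This vanishes by (4.2).

Hence there is a homomorphic section $s\colon H_1\to\hat X$. Each $h\in H$, with image $h_1\in H_1$, has a unique representative of the form $(s(h_1),e)$. The map $h\mapsto e$ is the required lift. ∎

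**Corollary 4.4.** *Let $X$ be a model with a frame on $\Omega$. There are an epimorphism of models $Y\to X$ with finite kernel and an admissible quotient $K$ of $Y$ in which all elements of order $p$ act trivially on $\Omega$.*

*Proof.* Let $P$ be the permutation group induced on $\Omega$. For $g\in P$ of order $p$, choose a point $\omega$ moved by $g$. A maximal chain of subgroups from $P_\omega$ to $P$ gives $P_\omega\le U_0\trianglelefteq U\le P$ with $|U:U_0|=p$ and $g\in U\setminus U_0$.

Pull back the extension $\mathbb Z/p^2\to\mathbb Z/p\cong U/U_0$ to obtain a class in
$$H^2(U,\mathbb F_p)=H^2(P,\mathbb F_p[P/U]).$$
The corresponding extension of $P$ does not split over $\langle g\rangle$, and its kernel is a quotient of $\mathbb F_p[\Omega]$. Let $E$ be the fibre product over $P$ of these extensions, for all $g$, and apply Proposition 4.3.

In the resulting group $Y$, every element of order $p$ maps trivially to $P$. So the $p$th powers of the elements acting non-trivially on $\Omega$ form a compact set not containing $1$. Let $K$ be the quotient by a sufficiently small open normal subgroup avoiding this set. ∎

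## 5. Making all big subgroups open

**Proposition 5.1.** *If $(Q,V)$ has a framed model, then it has a framed model $Y$ such that:*

(i) *every big subgroup of $Y$ is open;*

(ii) *for every $H\le Y$ of rank at most $r$, the map $H\to Q$ lifts to $Q^+$.*

*Proof.* Step 1 makes big subgroups open in each single coordinate. Steps 2 and 3 rule out dependence between coordinates. Step 4 gives (ii).

**Step 1.** *There is a model $X_1$, framed on a set $\Omega$, in which every big subgroup is $\{\omega\}$-open for every $\omega\in\Omega$.*

By Corollary 4.4, there is a model framed on a set $\Omega_0$, with an admissible quotient $K$ whose elements of order $p$ act trivially on $\Omega_0$. Let $B\le T\wr\Xi$ be given by Lemma 3.4 for $(K^+,J_K)$. The kernel of $B\to K^+\to K$ has finite abelianisation, because it has an open subgroup with finite abelianisation. Proposition 4.2 gives a model $X_1\le B\wr\Delta$, framed on $\Omega=\Xi\times\Delta$.

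Let $H\le X_1$ be big, and let $\omega=(\xi,\delta)$. By Lemma 2.2(b), the image of $H$ in $K$ contains an elementary abelian group of dimension $2p+2$. This group acts trivially on $\Omega_0$. Apply Proposition 4.2(b) to its preimage in $H$. We obtain a subgroup of $H_\delta$ whose image in $K$ is elementary abelian of dimension at least $2$.

The $\delta$-components of this subgroup form a subgroup of $B$ with the same image in $K$, by Proposition 4.2(a). By Lemma 2.3, its image in $K^+$ meets $J_K$ in dimension at least $1+p^2>4$. Lemma 3.4, with $\xi_1=\xi_2=\xi$, now shows that the $\omega$-components of $H_\omega$ cover $T/T'$. Hence they fill $T$.

We keep this set $\Omega$ for the rest of the proof.

**Step 2.** *There is a model $X_2$, framed on a set $\Omega_2$ with an equivariant map to $\Omega$, such that every big subgroup is $\Sigma$-open for each fibre $\Sigma$ of this map.*

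*Moreover, $X_2$ has an admissible quotient $K_2$ with an elementary abelian normal subgroup $J$, of dimension at least $4$ and acting trivially on $\Omega_2$, such that*
$$\dim\,(g-1)(\bar H\cap J)\ge4p+4 \tag{5.1}$$
*for every big $\bar H\le K_2$ and every $g\in K_2$ acting non-trivially on $\Omega$.*

By Corollary 4.4, we may assume that $X_1$ has an admissible quotient $K_1$ whose elements of order $p$ act trivially on $\Omega$. Apply Proposition 4.2 with $B=T^{K_1}\rtimes K_1$. This gives a model $X_2$, open in $T\wr\Omega_2$, where $\Omega_2=K_1\times\Delta$ for a new set $\Delta$. The assertion about fibres follows from Proposition 4.2(c). By Proposition 4.2(a), an element with non-trivial image in $K_1$ moves every point of $\Omega_2$.

The group $\Lambda=X_2\cap L^{\Omega_2}$ is infinite, elementary abelian and normal. It contains $H^*$ for all $H\le X_2$. Let $H$ be big, and let $g\in X_2$ act non-trivially on $\Omega$. We claim that $(g-1)H^*$ is infinite.

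Suppose not. Then $g$ centralises an open subgroup $A$ of $H^*$. Some power $g_1$ of $g$ has image of order $p$ in $K_1$. This element preserves every fibre $\Sigma$, but moves every point $\alpha\in\Sigma$. By Lemma 3.3(a), $A$ has open image in $L^\Sigma$. So some element of $A$ has a non-trivial component at $\alpha$ and a trivial component at $g_1\alpha$. This element does not commute with $g_1$, a contradiction.

For an open normal subgroup $N$ of $X_2$ contained in $(X_2)_0$, the image of $(g-1)H^*$ in $X_2/N$ depends only on $HN$ and $gN$. Its dimension does not decrease when $N$ shrinks, and it is unbounded by the claim. The pairs $(H,g)$ under consideration form a compact space. So, for all sufficiently small $N$, this dimension is at least $4p+4$ for all pairs. Take $K_2=X_2/N$ with $N$ small, and let $J$ be the image of $\Lambda$.

**Step 3.** *There is a model $X_4$, framed on a set $\Omega_4$ that maps equivariantly onto the regular $Q$-set, in which every big subgroup is open.*

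Now take $B$, $\Xi$ and $k$ from Lemma 3.4 for $(K_2,J)$. Proposition 4.2, applied to $X_2$, gives a model $X_3\le B\wr\Delta$, framed on $\Omega_3=\Xi\times\Delta$. We have equivariant maps
$$\Omega_3\to\Omega_2\to\Omega\qquad\text{and}\qquad\Omega_3\to K_2,\quad(\xi,\delta)\mapsto k(\xi).$$

Choose one $X_3$-orbit $\Omega_4\subseteq\Omega_3$, and let $X_4$ be the image of $X_3$ in $T\wr\Omega_4$. The second map shows that $X_3\to K_2$ factors through $X_4$. So $X_4$ is a framed model by (M1), and $\Omega_4$ maps onto the regular $Q$-set. Call the non-empty fibres of $\Omega_4\to\Omega$ *blocks*.

Every big subgroup of $X_4$ is the image of a big subgroup $H\le X_3$. By Proposition 4.2(c), $H$ is $\Sigma$-open for every block $\Sigma$. We verify the remaining hypothesis of Lemma 3.3(b).

Let $\alpha_i=(\xi_i,\delta_i)$, for $i=1,2$, lie in different blocks. Some element of $X_3$ takes $\alpha_2$ to $\alpha_1$. Its image in $K_2$ is
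$$g=k(\xi_1)k(\xi_2)^{-1},$$
and $g$ acts non-trivially on $\Omega$.

Let $\bar H$ be the image of $H$ in $K_2$. Let $H_1$ consist of the elements of $H$ that map into $J$ and fix both $\delta_1$ and $\delta_2$. By two applications of Proposition 4.2(b), the image $W$ of $H_1$ has codimension at most $4p$ in $\bar H\cap J$. Write $\nu=g-1$, a nilpotent operator on $J$. By (5.1), $\dim\nu W\ge4$.

Choose $v\in W$ with $\nu v\neq0$. Then $v$ and $\nu v$ span a plane $Z$. At most $|W|/p^2$ vectors $w\in W$ satisfy $\nu w\in Z$. For each $\lambda\in\mathbb F_p$, at most $p^2$ vectors satisfy $(1+\lambda\nu)w\in Z$. Since $|W|\ge p^4$, we have $|W|/p^2+p^3<|W|$. So some $w\in W$ makes $v,w,g\cdot v,g\cdot w$ linearly independent. Equivalently, the four vectors $k(\xi_i)^{-1}\cdot v$ and $k(\xi_i)^{-1}\cdot w$ are independent.

Lift $v,w$ to $x,y\in H_1$, and let $x_i,y_i\in B$ be their $\delta_i$-components. These have images $v,w$ in $K_2$, by Proposition 4.2(a). Lemma 3.4 gives a word $\mathsf w$ such that $h=\mathsf w(x,y)$ fixes $\alpha_1$ and $\alpha_2$, with
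$$\rho\theta_{\alpha_1}(h)\ne1,\qquad\rho\theta_{\alpha_2}(h)=1.$$

The element $h$ lies in the kernel of the action of $H$ on $\Omega$. This kernel is open in $H$ and preserves every block. By Lemma 3.3(b), its image in $X_4$ is open.

**Step 4.** The module $\mathbb F_p[\Omega_4]$ maps onto $\mathbb F_p[Q]$. So $J_Q$ is a quotient of some $\mathbb F_p[\Omega_4]^n$. Apply Proposition 4.3 to $X_4$ with $P=Q$ and $E=Q^+$. The resulting framed model $Y$ satisfies (ii). It satisfies (i) because $Y\to X_4$ has finite kernel. ∎

## 6. Proof of Theorem A

### 6.1. The group

We construct pairs $(Q_n,V_n)$, each having a framed model, and epimorphisms $Q_{n+1}\to Q_n$. Start with $Q_1=V_1=T/T'$. The group $T$ is a model of this pair, framed on one point.

Given $(Q_n,V_n)$, take $Y$ from Proposition 5.1. Every sufficiently small open normal subgroup $M$ of $Y$ lies in $\ker(Y\to Q_n)$ and has the following properties.

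- **(a)** $Y/M$ has rank at least $n$.
- **(b)** Every subgroup of $Y$ whose image in $Q_n$ has rank greater than $r$ contains $M$.
- **(c)** If $y\in Y$ has non-trivial image in $Q_n$, then $y^p\notin M$.
- **(d)** If the image of $H\le Y$ in $Q_n$ is non-cyclic of order at least $r$, then $HM/M$ has rank greater than $r$.

Indeed, (a) holds because $Y$ has infinite rank, and (b) follows from Proposition 5.1(i) and Lemma 2.1.

By Lemma 2.3, $Q_n^+\to Q_n$ splits over no subgroup of order $p$. So Proposition 5.1(ii) gives $y^p\ne1$ for $y$ as in (c). Similarly, if $H$ as in (d) had rank at most $r$, it would have a homomorphic image in $Q_n^+$ of rank at least $1+r$, which is impossible. Both conclusions are visible in finite quotients, and compactness makes the choice of $M$ uniform.

Put
$$Q_{n+1}=Y/\Phi(M),\qquad V_{n+1}=M/\Phi(M).$$
Then $Y$ is a framed model of the new pair, so the recursion continues.

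By (M1), $Q_{n+1}$ is a model of $(Q_n,V_n)$. Since $V_{n+1}$ maps trivially to $Q_n$, (M2) shows that every model of $(Q_{n+1},V_{n+1})$ is a model of $(Q_n,V_n)$. Hence $Q_m$ is a model of $(Q_n,V_n)$ for all $m>n$, and so is
$$G=\varprojlim Q_m .$$
In particular, $G$ is finitely generated. It has infinite rank by (a), and it is torsion-free by (c).

Let $H\le G$ be non-procyclic. As $H$ is infinite, its image in some $Q_n$ is non-cyclic of order at least $r$. By (d), its image in $Q_{n+1}$ has rank greater than $r$. By (b) at the next stage, its image in $Q_{n+2}$ contains $V_{n+2}$. Since $G$ is a model of $(Q_{n+2},V_{n+2})$, (2.1) shows that $H$ contains the preimage of $V_{n+2}$. So $H$ is open.

Finally, two elements independent modulo $\Phi(G)$ generate a non-procyclic, hence open, subgroup. Replacing $G$ by this subgroup proves all of Theorem A except statement (2).

### 6.2. The Hausdorff spectrum

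We need an exponent bound of a known type; compare Komma and Thomas [KoT]. We include a proof valid for all primes.

**Lemma 6.1.** *Let $P$ be a finite $p$-group of class at most $n$ such that $P/Z(P)$ has exponent dividing $p^j$. If $k\ge1$, $a\ge0$ and $kp^a\ge n$, then $\gamma_{k+1}P$ has exponent dividing $p^{j+a}$.*

*Proof.* We use downward induction on $k$, the case $k\ge n$ being trivial. Put $q=p^{j+a}$, and let $u\in\gamma_kP$ and $v\in\gamma_{k+1}P$. The Hall–Petrescu formula gives
$$u^qv^q=(uv)^q\prod_{i=2}^qc_i^{\binom qi},\qquad c_i\in\gamma_i\langle u,v\rangle\le\gamma_{ik+1}P.$$
Let $p^b$ be the exact power of $p$ dividing $i$. If $b>a$, then $ik\ge n$ and $c_i=1$. Otherwise $ikp^{a-b}\ge n$. By induction, $c_i$ is then killed by $p^{j+a-b}$, which divides $\binom qi$. Hence $(uv)^q=u^qv^q$.

Take $v=[u,x]$ with $x\in P$. Since $u^q$ is central, we get $[u,x]^q=1$. These commutators generate $\gamma_{k+1}P$, on which the $q$th power map is a homomorphism. ∎

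**Proposition 6.2.** *Let $G$ be an infinite finitely generated pro-$p$ group with no infinite quotient of finite rank. Then, as $N$ runs over the open normal subgroups,*
$$\frac{\log\exp(G/N)}{\log|G:N|}\longrightarrow0\qquad\text{as }|G:N|\to\infty.$$

*Proof.* Fix $c\ge1$. Only finitely many open normal subgroups have a quotient of rank at most $\beta(c)$. Otherwise König's lemma would give an infinite descending chain of them, and hence an infinite quotient of finite rank. Let $U$ be their intersection.

The group $G/U'$ has finite rank, so it is finite. Choose $j_0$ such that the term $\Phi_{j_0}(G)$ of the Frattini series lies in $U'$.

Let $P=G/N$ have order $p^n$, and let $\bar U$ be the image of $U$. For some $j$ with $j_0\le j\le j_0+n/c$, the group $M=\Phi_j(P)$ satisfies $d(M)\le c$. By Lemma 2.2(a), $\bar U$ centralises $M/M'$. Since $M\le\bar U'$, the three subgroups lemma gives
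$$M'\le[M,\bar U']\le[M,\bar U,\bar U]\le[M',\bar U].$$
Thus $M'=1$, and $M$ is central in $\bar U$. So $\bar U/Z(\bar U)$ has exponent dividing $p^j$.

By Lemma 6.1, $\bar U'$ has exponent dividing $p^{j+\lceil\log_pn\rceil}$. Also, $P/\bar U'$ has exponent dividing $p^{j_0}$. Therefore
$$\log_p\exp P\le2j_0+n/c+\lceil\log_pn\rceil .$$
Divide by $n$, let $n\to\infty$, and then let $c\to\infty$. ∎

Let $G$ be the group from §6.1. A normal subgroup of infinite index is procyclic, so the corresponding quotient has infinite rank. Hence Proposition 6.2 applies.

Let $(G_i)$ be any filtration series. A non-open subgroup $H$ is procyclic, so $|HG_i:G_i|\le\exp(G/G_i)$, and $H$ has dimension $0$. Open subgroups have dimension $1$. This completes the proof of Theorem A. ∎

## 7. Soluble groups

Fix a filtration series $(G_i)$ of an infinite pro-$p$ group $G$. Write
$$m_i=\log_p|G:G_i|,\qquad f_i(H)=\log_p|HG_i:G_i|.$$
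The following lemma is a variant of [KTZ, Theorem 5.4] that does not require any dimension to be a proper limit.

**Lemma 7.1.** *Let $N\trianglelefteq U\le G$ and $\eta\le\operatorname{hdim}U$. Suppose that $\operatorname{hdim}H\le\eta$ whenever $N\le H\le U$ and $H/N$ is finitely generated. Then $\eta\in\operatorname{hspec}(G)$.*

*Proof.* Consider the subgroups $H$ between $N$ and $U$ such that
$$f_i(H)\ge\min\{\eta m_i,f_i(U)\}\quad\text{for all }i.$$
By compactness, the intersection of a chain of such subgroups is again one. So there is a minimal such $H$, and $\operatorname{hdim}H\ge\eta$.

Suppose that $\operatorname{hdim}H>\eta$. Then $H/N$ is not finitely generated, and there is $i_0$ with $f_i(H)-1\ge\eta m_i$ for all $i\ge i_0$. Infinitely many maximal open subgroups of $H$ contain $N$. So one of them, say $H_1$, does not contain $H\cap G_{i_0}$. Then $f_i(H_1)=f_i(H)$ for $i\le i_0$, and $f_i(H_1)\ge f_i(H)-1$ for all $i$. This contradicts minimality. ∎

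**Proof of Theorem B(1).** We use [KTZ, Proposition 4.2]. It states that, for a finitely generated non-analytic pro-$p$ group $G$ and $\mathcal S\in\{\mathcal P,\mathcal F,\mathcal D\}$,
$$N\trianglelefteq H\le G\ \text{ and }\ H/N\text{ analytic}\quad\Longrightarrow\quad\operatorname{hdim}H=\operatorname{hdim}N. \tag{7.1}$$
Given $\eta\in(0,1]$, let $U$ be the last term of the derived series with $\operatorname{hdim}U\ge\eta$. By (7.1), Lemma 7.1 applies with $N=U'$. The trivial subgroup supplies the value $0$. ∎

For the lower $p$-series $P_i(G)$ we need one more estimate.

**Lemma 7.2.** *Let $G$ be a finitely generated pro-$p$ group of infinite rank, and let $N\trianglelefteq G$ with $G/N$ of finite rank. Then there is $c>0$ such that $\log_p|NP_i(G):P_i(G)|\ge ci$ for all large $i$.*

*Proof.* Let $U/N$ be a uniform open normal subgroup of $G/N$. Suppose that $N\cap P_n(U)\le P_{n+1}(U)$ for some $n\ge4$. Uniformity gives
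$$P_n(U)=U^{p^{n-1}}\bigl(N\cap P_n(U)\bigr)\le U^{p^{n-1}}P_{n+1}(U).$$
Hence $P_n(U)=U^{p^{n-1}}$. Writing $\mathcal D_m$ for the dimension subgroups of $U$, we obtain $\gamma_nU\le U^{p^{n-1}}\le\mathcal D_{n+2}$.

Choose $m\in\{n,n+1\}$ prime to $p$. Lazard's formula $\mathcal D_m=\prod_{ip^j\ge m}(\gamma_iU)^{p^j}$ gives
$$\mathcal D_m=(\gamma_mU)\,\mathcal D_{m+1}=\mathcal D_{m+1}.$$
A finitely generated pro-$p$ group with two equal consecutive dimension subgroups has finite rank [DDMS, Theorem 11.4]. This is a contradiction.

Therefore $\log_p|N:N\cap P_n(U)|\ge n-4$ for all $n$. Put $e=|G:U|$. We have $P_e(G)\le U$, and the $e$th power of the augmentation ideal of $\mathbb F_p[G/U]$ is zero. Applying this to the modules $P_n(U)/P_{n+1}(U)$ gives $P_{en}(G)\le P_n(U)$ by induction. The lemma follows. ∎

**Proof of Theorem B(2).** Take $G_i=P_i(G)$. If $N\trianglelefteq H\le G$ and $H/N$ has finite rank, then
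$$f_i(H)-f_i(N)\le\log_p|H:NH^{p^i}|=O(i).$$
So if $m_i/i\to\infty$, then (7.1) holds, and the spectrum is $[0,1]$ as before.

Assume instead that $\limsup i/m_i>0$. Let $N$ be the first term of the derived series that is not finitely generated. It exists because $G$ has infinite rank. The quotient $G/N$ has finite rank, so $m_i-f_i(N)\le Ci$ for some $C>0$. Lemma 7.2, applied to $G/\Phi(N)$, gives $f_i(N)-f_i(\Phi(N))\ge ci$ for large $i$. Thus
$$1-\frac{f_i(\Phi(N))}{m_i}\ \ge\ 1-\frac{f_i(N)}{m_i}+\frac{ci}{m_i}\ \ge\ \Bigl(1+\frac cC\Bigr)\Bigl(1-\frac{f_i(N)}{m_i}\Bigr).$$

Take upper limits, using the middle expression if $\operatorname{hdim}N=1$ and the last one otherwise. In both cases $\operatorname{hdim}\Phi(N)<\operatorname{hdim}N$. Finitely generated subgroups of $N/\Phi(N)$ are finite. So Lemma 7.1 gives
$$[\operatorname{hdim}\Phi(N),\ \operatorname{hdim}N]\subseteq\operatorname{hspec}^{\mathcal L}(G).\qquad∎$$

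Together with [HKT1], this shows that a finitely generated soluble pro-$p$ group is $p$-adic analytic if and only if its spectrum for the lower $p$-series is finite.
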